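\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{assumptionA}{Assumption}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Random walks in reversible environments without a spectral gap]{Random walks in reversible dynamic environments: law of large numbers and antisymmetry without a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finite-range random walks on $\bbZ^d$ whose jump rates are the sum of a fixed symmetric part and of an antisymmetric part of strength $\e$, modulated by a reversible Markov environment. Assuming only that the environment is translation invariant and ergodic, we prove a strong law of large numbers and the relation $v(-\e)=-v(\e)$ for the velocity, in every dimension and for every $\e$ for which the rates are nonnegative. In particular, the walk on the symmetric exclusion process has a velocity at every density. If the environment has a spectral gap, the velocity is analytic on the whole parameter range. For the East model at density $1/2$, we prove that the velocity is negative for small $\e>0$ and has only finitely many zeros.
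\end{abstract}

\maketitle

\section{Introduction}

In \cite{ABF16}, Avena, Blondel and Faggionato studied random walks on $\bbZ^d$ whose jump rates contain an antisymmetric perturbation of strength $\e$, dictated by a reversible Markov environment. Their main theorem is the relation
\[
v(-\e)=-v(\e)
\]
for the asymptotic velocity. Its proof rests on the series expansion of \cite{ABF18}. It therefore needs a spectral gap for the environment, and a perturbation smaller than the gap.

Blondel \cite{B} removed both restrictions for a nearest-neighbour walk on $\bbZ$, under the hypothesis that the two velocities exist. Higher dimensions and longer jumps are left as an open problem there. The existence of the velocity is itself a difficult question, and it can fail in general environments \cite[Section 9]{BHT}. It is known under uniform mixing conditions \cite{AdHR,RV} and, for $d=1$, under sufficiently fast polynomial decay of correlations \cite{BHT,Al}. Results for slowly mixing environments use specific features of the dynamics. They include independent particles in $d\geq5$ \cite{BV}, a class of monotone systems on $\bbZ$ outside a countable set of densities \cite{CP}, and the symmetric exclusion process on $\bbZ$ outside one critical density \cite{HKT,CKR}. The law of large numbers at that density is listed as open in \cite{CKR} (see also \cite{CP}).

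We show here that reversibility can replace all quantitative mixing assumptions. Theorem \ref{main} gives a strong law of large numbers and the antisymmetry relation for every ergodic reversible environment, in every dimension and on the whole range of $\e$, including its non-elliptic endpoints. The antisymmetry comes from an identity in law which holds at each fixed time. Moreover, if the velocity is not zero, then the environment seen by the walker has an invariant law equivalent to the equilibrium measure. The exclusion process is covered at all densities (cf.\ Corollary \ref{sep}).

Theorem \ref{main} requires the unperturbed rates to be independent of the environment. The statement of \cite[Theorem 3.1]{ABF16} does not include this condition, although the example for which its proof is written satisfies it. We show that without it the antisymmetry is false (cf.\ Proposition \ref{counter}). Under a spectral gap we also prove exponential ergodicity of the environment seen by the walker, and analyticity of the velocity, with no smallness condition (cf.\ Proposition \ref{gap}).

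We then turn to the East model at density $1/2$, for which $v(\e)<0$ was conjectured in \cite{ABF16} for all $\e>0$. We prove the correlation inequality proposed there as a criterion. This settles the conjecture for small $\e$ (cf.\ Corollary \ref{east}), but not on the whole range.

The main new estimate is Lemma \ref{key}: a walker who cannot see the future is unable to move ballistically while staying in a set of environments of small measure. Its proof uses an obstacle problem, in the spirit of the Chacon--Ornstein filling scheme. This was suggested by the use of an obstacle problem for Riesz transforms in \cite{OSS}. To reach almost sure statements we adapt the concatenation argument of Katznelson and Weiss \cite{KW} and Ornstein's coupling. The passage from continuous to discrete time is taken from \cite{B}, and identity \eqref{inter} below is an algebraic counterpart of the non-crossing property used there.

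\section{Preliminaries}

\subsection{Definitions}
Let $\Omega=E^{\bbZ^d}$ with $E$ Polish, for instance $E=\{0,1\}$. We set $\tau_x\eta(y):=\eta(x+y)$ and $\tau_xf:=f\circ\tau_x$. The environment is a c\`adl\`ag Markov process $(\xi_t)_{t\geq0}$ on $\Omega$, with semigroup $P_t$ and generator $\cL_{\rm env}$.

\begin{assumptionA}\label{A1}
The environment has the following properties:
\begin{itemize}
\item[(i)] (Reversibility) It is reversible w.r.t.\ a translation invariant probability measure $\mu$.
\item[(ii)] (Ergodicity) If $f\in L^2(\mu)$ and $P_tf=f$ for all $t$, then $f$ is constant.
\item[(iii)] (Translation invariance) $P_t\tau_x=\tau_xP_t$ on $L^2(\mu)$ for all $t$ and $x$.
\end{itemize}
\end{assumptionA}

This is Assumption 1 of \cite{ABF16} with the spectral gap removed. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_p$ for the scalar product of $L^2(\mu)$ and the norm of $L^p(\mu)$.

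\begin{assumptionA}\label{A2}
The jump rates have the form
\[
r_\e(y,\eta)=r(y)+\e\,\alpha(y)\,g(\eta),
\]
where $r$ is a symmetric probability on $\bbZ^d$ with finite support, $\alpha(-y)=-\alpha(y)$, and $g:\Omega\to\bbR$ is bounded and measurable.
\end{assumptionA}

We call $\e$ \emph{admissible} if all rates are nonnegative, that is, if $|\e\alpha(y)|\sup|g|\leq r(y)$ for all $y$. The normalization of $r$ only fixes the unit of time. The perturbations $\alpha(y)\bar r_\e(\eta)$ with $\bar r_{-\e}=-\bar r_\e$ of \cite{ABF16} are covered by taking $g=\bar r_\e$ and parameter $\pm1$.

The walk $X^{(\e)}$ starts at $0$. When its clock rings at time $t$, it jumps from $x$ to $x+y$ with probability $r_\e(y,\tau_x\xi_t)$. In \emph{continuous time} the clock is an independent Poisson process of rate $1$. We also allow \emph{discrete time}, where $X_{n+1}-X_n$ has law $r_\e(\cdot,\tau_{X_n}\xi_n)$. The joint law of environment and walk is denoted by $\bbP_\eta$ if $\xi_0=\eta$, and by $\bbP_\mu$ if $\xi_0$ has law $\mu$.

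\begin{definition}{\bf ($\e$-RW, \cite{ABF16})}
The $\e$-RW is the continuous-time walk with $\Omega=\{0,1\}^\bbZ$, $r(\pm1)=1/2$, $\alpha(\pm1)=\pm1$ and $g(\eta)=2\eta(0)-1$. Its admissible range is $[-1/2,1/2]$.
\end{definition}

\subsection{Environment seen by the walker}
This is the Markov process $\eta_t:=\tau_{X_t}\xi_t$. For any $\bbZ^d$-valued random variable $Y$, the law of $\tau_Y\xi_t$ under $\bbP_\mu$ is absolutely continuous w.r.t.\ $\mu$, by a union bound over the values of $Y$. Null sets thus play no role, and relations between functions on $\Omega$ are understood $\mu$-a.e. The three classical facts from ergodic theory that we use are stated in Appendix \ref{app}.

\section{Law of large numbers and antisymmetry}

\subsection{Ergodic environments}
Our main result is the following.

\begin{Theorem}\label{main}
Suppose that Assumptions \ref{A1} and \ref{A2} hold and that $\e$ is admissible. Then, both in continuous and in discrete time:
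\begin{itemize}
\item[(i)] There is a deterministic $v(\e)\in\bbR^d$ such that $X^{(\e)}_t/t\to v(\e)$, $\bbP_\mu$-a.s.
\item[(ii)] For each $t$, the variables $X_t^{(-\e)}$ and $-X^{(\e)}_t$ have the same law under $\bbP_\mu$. In particular,
\[
v(-\e)=-v(\e).
\]
\item[(iii)] If $v(\e)\neq0$, then $(\eta_t)$ has an invariant probability measure equivalent to $\mu$.
\end{itemize}
\end{Theorem}

The symmetric simple exclusion process with a Bernoulli product measure satisfies Assumption \ref{A1}. Indeed, a function with zero Dirichlet form is invariant under finite permutations of the sites, so it is constant by the Hewitt--Savage law. Taking $r(\pm1)=1/2$, $\e\alpha(\pm1)=\pm1/2$ and $g(\eta)=(2p_\bullet-1)\eta(0)+(2p_\circ-1)(1-\eta(0))$, we obtain the following.

\begin{Corollary}\label{sep}
Consider the nearest-neighbour walk on the stationary symmetric simple exclusion process on $\bbZ$ which steps to the right with probability $p_\bullet$ from an occupied site and $p_\circ$ from an empty one. For all $p_\bullet,p_\circ\in[0,1]$ and every density, it satisfies a strong law of large numbers with a deterministic velocity.
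\end{Corollary}

This includes the critical density of \cite{CKR}. We do not determine the value of the velocity there.

\subsection{Environments with a spectral gap}
With a gap, no structure is needed on the rates. The next statement removes the smallness condition from the ergodic theorem and the law of large numbers of \cite{ABF18}.

\begin{Proposition}\label{gap}
Suppose that Assumption \ref{A1} holds and that, for some $\gamma>0$, $\|P_tf-\mu(f)\|_2\leq e^{-\gamma t}\|f\|_2$ for all $f$ and $t$. Consider a continuous-time walk with arbitrary bounded measurable rates $c(y,\eta)\geq0$ of finite range in $y$, and let $\Pi_t$ be the semigroup of $(\eta_t)$. Then $(\eta_t)$ has an invariant probability $h\mu$ with $0<h\in L^2(\mu)$, and for some $C<\infty$
\begin{equation}\label{expo}
\|\Pi_tf-\mu(hf)\|_2\leq Ce^{-t/C}\|f\|_2,\qquad f\in L^2(\mu),\ t\geq0.
\end{equation}
Moreover $X_t/t\to\sum_yy\,\mu(h\,c(y,\cdot))$, $\bbP_\mu$-a.s. If the rates are affine in a parameter $\e$ ranging in a compact interval, then this velocity extends analytically to a neighbourhood of the interval.
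\end{Proposition}

The antisymmetry, on the other hand, does not extend to unperturbed rates that depend on the environment.

\begin{Proposition}\label{counter}
There exist a Feller environment on $\{0,1\}^\bbZ$ satisfying Assumption \ref{A1} with a spectral gap, and local rates $r(y,\eta)$ of finite range with
\begin{equation}\label{abfcond}
r(y,\eta)=r(-y,\tau_y\eta),\qquad \sum_yy\,r(y,\eta)=0,
\end{equation}
such that, for $|\e|\leq1$, the walk with rates $r(y,\eta)+\e y\eta(0)\one_{\{|y|=1\}}$ has velocity $v(\e)=48\e/(72-\e)$.
\end{Proposition}

This example satisfies all the hypotheses of \cite[Theorem 3.1]{ABF16}, and its velocity is not odd.

\section{The $\e$-RW on the East model}

\begin{definition}{\bf (East dynamics at density $1/2$)}
Each site $x\in\bbZ$ carries an independent Poisson clock of rate $1$. When it rings, $\xi(x)\in\{0,1\}$ is replaced by a fair coin toss if $\xi(x+1)=0$, and is left unchanged otherwise.
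\end{definition}

This process satisfies Assumption \ref{A1}, with $\mu$ the Bernoulli product measure of density $1/2$, and it has a spectral gap \cite{AD}. It is not attractive. Nevertheless, the spins $\sigma_t(x):=2\xi_t(x)-1$ obey an analogue of the first Griffiths inequality.

\begin{Proposition}\label{griff}
For any sites $x_1,\dots,x_n$ and times $t_1,\dots,t_n$, it holds $\bbE_\mu[\prod_i\sigma_{t_i}(x_i)]\geq0$. Moreover, for all $s,t>0$ and $y\geq1$,
\begin{equation}\label{crit}
\bbE_\mu\big[\xi_0(0)\,\sigma_t(y)\,\xi_{t+s}(0)\big]>0.
\end{equation}
\end{Proposition}

By \cite[Propositions 3.2 and 4.5]{ABF16}, the $\e$-RW in this environment satisfies $v(\e)=\kappa\e^3+O(\e^5)$, and $\kappa<0$ provided that \eqref{crit} holds. Together with the analyticity in Proposition \ref{gap}, this gives the following.

\begin{Corollary}\label{east}
For the $\e$-RW on the East model at density $1/2$, there is $\e_0>0$ such that $v(\e)<0<v(-\e)$ for $0<\e<\e_0$. Moreover, $v$ has only finitely many zeros in $[-1/2,1/2]$.
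\end{Corollary}

To obtain all of \cite[Conjecture 4.3]{ABF16}, one would still have to exclude zeros other than $\e=0$.

\section{Proofs}

Theorem \ref{main} is trivial if $\e\alpha g\equiv0$. Otherwise we replace $g$ by $g/\sup|g|$ and $\alpha$ by $\e\alpha\sup|g|$. In Sections \ref{s1}--\ref{s3} we may therefore assume that
\[
\e=1,\qquad |g|\leq1,\qquad |\alpha|\leq r,\qquad\alpha\not\equiv0.
\]

\subsection{Proof of the identity in law in Theorem \ref{main}-(ii)}\label{s1}
Consider the matrices $M(x,y):=r(y-x)$ and $D(x,y):=\alpha(y-x)$. They commute, $M$ is symmetric and $D$ is antisymmetric. Let $\omega_1,\dots,\omega_N$ be the environments used for the successive jumps that make up $X_t$, and let $G_i$ be the diagonal matrix with entries $g(\tau_x\omega_i)$. Given this sequence, the walk with parameter $\pm1$ has transition matrix $(M\pm G_1D)\cdots(M\pm G_ND)$. Since
\[
D(M+G_iD)=(M+DG_i)D=(M-G_iD)^{\top}D,
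\]
we get
\begin{equation}\label{inter}
D\,(M+G_1D)\cdots(M+G_ND)=\big[(M-G_ND)\cdots(M-G_1D)\big]^{\top}D.
\end{equation}
The laws of the environment and of the clock are invariant under time reversal. Hence $(\omega_N,\dots,\omega_1)$ has the same law as $(\omega_1,\dots,\omega_N)$, and this law is translation invariant. Let $q$ and $q'$ be the laws of $X^{(1)}_t$ and $-X_t^{(-1)}$. Taking expectations in \eqref{inter} gives $\alpha*q=\alpha*q'$. The Fourier transform of $\alpha$ is a nonzero trigonometric polynomial, so it is nonzero on a dense set. Those of $q$ and $q'$ are continuous, and therefore $q=q'$. \qed

\subsection{Proof of Theorem \ref{main}-(i) and (iii)}\label{s2}
In discrete time, the environments used at successive jumps form a stationary Markov chain with kernel $P=P_1$. In continuous time the same holds with $P=\int_0^\infty e^{-t}P_t\,dt$. In both cases $P$ is self-adjoint, commutes with translations and is positivity improving (Lemma \ref{improving}).

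It is enough to treat the discrete-time walk driven by this chain. For (i), this follows from the law of large numbers for the Poisson clock. For (iii), let $\mathcal K:=\sum_yr_1(y,\cdot)\tau_y$. An invariant density $f$ for the chain seen by the walker solves $f=P\mathcal K^*f$. When $P=(1-\cL_{\rm env})^{-1}$, this reads $(\cL_{\rm env}+\mathcal K^*-1)f=0$ in $L^1(\mu)$, which is invariance in continuous time.

From now until the end of Section \ref{s3}, time is discrete and $(\xi_n)$ denotes the chain with kernel $P$. The transition operator of $\eta_n=\tau_{X_n}\xi_n$ is
\[
T=S+gA,\qquad S:=\sum_yr(y)\tau_yP,\qquad A:=\sum_y\alpha(y)\tau_yP.
\]
Here $S$ is a self-adjoint Markov operator, $A$ is skew-adjoint, $SA=AS$, and $S-A$ preserves positivity. The process $X_n-\big(\sum_yy\alpha(y)\big)\sum_{i<n}g(\eta_i)$ is a martingale with bounded increments, so it is $o(n)$ a.s. It remains to study the averages of $g(\eta_i)$.

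Suppose first that $T$ has an invariant probability $\nu\ll\mu$. If $\mu(B)>0$, then $T\one_B>0$ a.e., so $\nu(B)=\nu(T\one_B)>0$. Thus $\nu$ is equivalent to $\mu$. For the same reason $T\one_B=\one_B$ forces $\mu(B)\in\{0,1\}$, so $\nu$ is ergodic. By Birkhoff's theorem $\frac1n\sum_{i<n}g(\eta_i)\to\nu(g)$, $\bbP_\mu$-a.s.

The opposite case is the core of the proof.

\begin{Proposition}\label{null}
If $T$ has no invariant probability $\nu\ll\mu$, then
\[
\limsup_{n\to\infty}\frac1n\sum_{i<n}g(\eta_i)\leq0\qquad\bbP_\mu\text{-a.s.}
\]
\end{Proposition}

Replacing $(g,\alpha)$ by $(-g,-\alpha)$ does not change the walk, so the proposition also gives $\liminf\geq0$. Hence in this case $X_n/n\to0$ a.s., and both (i) and (iii) follow. \qed

\subsection{Proof of Proposition \ref{null}}\label{s3}
We first reduce to nearest-neighbour steps. Choose $y_1,\dots,y_m$, one in each pair $\{y,-y\}$ of the support of $r$, with $\alpha_i:=\alpha(y_i)\geq0$. Put $r_i:=r(y_i)$, or $r_i:=r(0)/2$ if $y_i=0$. Let $x\in\bbZ^m$ act on $\Omega$ by $\tau_{x_1y_1+\dots+x_my_m}$. The walk on $\bbZ^m$ which steps by $\pm e_i$ with probability $r_i\pm\alpha_ig$ produces the same chain $(\eta_n)$. Below we only use that the action preserves $\mu$ and commutes with $P$. We may thus rename $m$ as $d$ and assume that the steps are $\pm e_i$, with $r_i>0$ and $0\leq\alpha_i\leq r_i$. The constants $c,C,K$ depend only on the $r_i$ and $\alpha_i$, unless indicated by a subscript.

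The local drift is always parallel to $a:=(\alpha_1,\dots,\alpha_d)/\sum_i\alpha_i$. For $x\in\bbZ^d$ define
\[
\ell(x):=\sum_ix_i,\qquad x^\perp:=x-\ell(x)a,\qquad\|x\|:=|x^\perp|+|\ell(x)|^{1/2},
\]
and let $\bbH:=\{x:\ell(x)\in\{0,-2,-4,\dots\}\}$. Then $\|x-y\|$ is a distance. Counting points on each level set of $\ell$, we get for all $R\geq0$
\begin{equation}\label{vol}
c(1+R)^{d+1}\leq\#\{x\in\bbH:\|x\|\leq R\}\leq\#\{x:\|x\|\leq R\}\leq C(1+R)^{d+1}.
\end{equation}
Given the whole environment, $X_t^\perp$ is a martingale with bounded increments. Also $|\ell(X_t-X_0)|\leq t$. By Azuma's inequality, for any starting point, $t\geq1$ and $u\geq0$,
\begin{equation}\label{tail}
\bbP\big(\|X_t-X_0\|\geq u\sqrt t\ \big|\ (\xi_n)_{n\geq0}\big)\leq Ce^{-cu^2}.
\end{equation}

We will bound the expected speed of controlled walks, deduce that the expected speed of $X$ is eventually small from all points near the origin, and finally control the fluctuations.

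\subsubsection{Steered walks}
A \emph{steered walk} is a process $(Y_n,b_n)$ in $\bbZ^d\times[-1,1]$ with $Y_0=0$ and the following property. The triple $(\xi_n,Y_n,b_n)$ is adapted to some filtration $(\cF_n)$ and, given $\cF_n$, the variables $\xi_{n+1}$ and $Y_{n+1}-Y_n$ are independent, with laws $P(\xi_n,\cdot)$ and $r+b_n\alpha$. We write $\zeta_n:=\tau_{Y_n}\xi_n$. For a measurable $B\subset\Omega$, the \emph{gain} at time $n$ is
\[
\Gamma_n^B:=b_n-b_n^+\one_B(\zeta_n).
\]

\begin{Lemma}\label{key}
For every steered walk, every $B$ and every $\beta\in(0,1)$,
\[
(1-\beta)\sum_{n\geq0}\beta^n\,\bbE_\mu[\Gamma^B_n]\leq\mu(B^c)^{1/2}.
\]
\end{Lemma}

\begin{proof}
The law of $\zeta_n$ is at most $(2n+1)^d\mu$. Hence there are bounded functions $F$ and $J$, with $|J|\leq F$, such that
\[
\langle F,\phi\rangle=(1-\beta)\sum_n\beta^n\bbE_\mu[\phi(\zeta_n)],\qquad
\langle J,\phi\rangle=(1-\beta)\sum_n\beta^n\bbE_\mu[b_n\phi(\zeta_n)].
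\]
From $\bbE_\mu[\phi(\zeta_{n+1})|\cF_n]=S\phi(\zeta_n)+b_nA\phi(\zeta_n)$ we obtain $F=1-\beta+\beta SF-\beta AJ$. With $\mathcal R:=(1-\beta S)^{-1}$, this means
\begin{equation}\label{FJ}
F=1-\beta\mathcal RAJ.
\end{equation}
The map $u\mapsto(\beta Su-J)^+$ is a strict contraction of $L^\infty(\mu)$. Let $u\geq0$ be its fixed point and set
\[
I:=J+u-\beta Su=(J-\beta Su)^+.
\]
Then $0\leq I\leq J^+$ and $\mu(I)=\mu(J)+(1-\beta)\mu(u)\geq\mu(J)$.

Since $u=\mathcal R(I-J)$, equation \eqref{FJ} gives $F-\beta Au=1-\beta\mathcal RAI$. The operator $\mathcal RA$ is skew-adjoint, so $\langle I,\mathcal RAI\rangle=0$. Using $F\geq J$ and $Au\leq Su$, we find
\[
\mu(I)=\langle I,F-\beta Au\rangle\geq\langle I,J-\beta Su\rangle=\|I\|_2^2.
\]
As $\mu(I)\leq\|I\|_2$, it follows that $\|I\|_2\leq1$. Therefore
\[
\mu(J)\leq\mu(I\one_B)+\mu(I\one_{B^c})\leq\mu(J^+\one_B)+\mu(B^c)^{1/2}.
\]
Finally, the definition of $J$ with $\phi=\one_{B\cap\{J>0\}}$ shows that $\mu(J^+\one_B)$ is at most $(1-\beta)\sum_n\beta^n\bbE_\mu[b_n^+\one_B(\zeta_n)]$.
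\end{proof}

A steered walk can wait for a copy of $X$ started behind it, and then follow it. The next lemma bounds the cost of doing so.

\begin{Lemma}\label{pursuit}
There is $K\geq1$ with the following property. For each $x\in\bbH$ there is a steered walk such that, for all $B$, all $N\geq1$ and a.e.\ $\eta$,
\[
\bbE_\eta\Big[\sum_{n<N}\Gamma_n^B\Big]\geq\sum_{n<N}T^n(g-\one_B)(\tau_x\eta)-K\sqrt N\,\|x\|.
\]
\end{Lemma}

\begin{proof}
We construct $Y$ together with a copy of $X$ started at $x$. Let $g_n:=g(\tau_{X_n}\xi_n)$, and let $\theta\leq\infty$ be the first $n$ with $\ell(X_n-Y_n)=0$.

For $n<\theta$ set $b_n:=-1$. The pair $(X,Y)$ makes the steps
\[
(e_i,e_i),\qquad(-e_i,-e_i),\qquad(e_i,-e_i)
\]
with respective probabilities $r_i-\alpha_i$, $r_i-g_n\alpha_i$ and $(1+g_n)\alpha_i$. These have the required marginals. Steps of the third kind increase $\ell(X-Y)$ by $2$, and the others leave $X-Y$ unchanged. So at most $|\ell(x)|/2$ steps of the third kind occur before $\theta$, which gives
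\begin{equation}\label{p1}
\bbE_\eta\Big[\sum_{n<\theta\wedge N}(1+g_n)\Big]\leq\min\{2N,C|\ell(x)|\}\leq C\sqrt N\,\|x\|.
\end{equation}
Likewise, the martingale $(X_n-Y_n)^\perp$ has at most $|\ell(x)|/2$ nonzero increments before $\theta$, all bounded by $C$. At time $\theta$ it equals $X_\theta-Y_\theta$. Hence
\begin{equation}\label{p2}
\bbE_\eta\big[|X_\theta-Y_\theta|\,\one_{\{\theta<N\}}\big]\leq C\|x\|.
\end{equation}

For $n\geq\theta$ set $b_n:=g_n$, so that the two steps must have the same law. Let $s$ be the sign of $g_n$, with $s=1$ if $g_n=0$. This law gives mass at least $r_i$ to $se_i$. For each $i\geq2$ such that the $i$-th coordinates of $X_n$ and $Y_n$ differ, let the pair make each of the steps $(se_i,se_1)$ and $(se_1,se_i)$ with probability $\min_jr_j/d$. The remaining masses of the two marginals are nonnegative and equal, and we use them to make identical steps.

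Then $\ell(X-Y)$ stays equal to $0$. Each coordinate $i\geq2$ of $X-Y$ is a lazy simple symmetric random walk absorbed at $0$, and $X=Y$ once all of them are absorbed. Started from $z$, such a walk survives $n$ steps with probability at most $C|z|/\sqrt{n+1}$. By \eqref{p2},
\begin{equation}\label{p3}
\bbE_\eta\big[\#\{n:\theta\leq n<N,\ X_n\neq Y_n\}\big]\leq C\sqrt N\,\|x\|.
\end{equation}
The lemma follows from \eqref{p1}, \eqref{p3} and the pointwise bound
\[
\Gamma^B_n\geq(g-\one_B)(\tau_{X_n}\xi_n)-(1+g_n)\one_{\{n<\theta\}}-\one_{\{n\geq\theta,\,X_n\neq Y_n\}}.\qedhere
\]
\end{proof}

\subsubsection{Expected speed at large scales}
For $k\geq0$ define
\[
V_k:=2^{-k}\sum_{n<2^k}T^ng,\qquad W_k:=\sup_{x\in\bbZ^d}\big(\tau_xV_k-2^{-k/2}\|x\|\big).
\]
Note that $-1\leq V_k\leq W_k\leq1$ and that
\begin{equation}\label{slow}
|T^tV_k-V_k|\leq2\min\{1,2^{-k}t\}\leq2^{1-k/2}\sqrt t.
\end{equation}

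\begin{Lemma}\label{limsup}
Under the hypothesis of Proposition \ref{null}, $\limsup_kW_k\leq0$ a.e.
\end{Lemma}

\begin{proof}
We begin with the one-sided versions
\[
\widetilde W_k:=\sup_{x\in\bbH}\big(\tau_xV_k-K2^{-k/2}\|x\|\big),\qquad w:=\limsup_k\widetilde W_k,
\]
which take values in $[-1,1]$.

\smallskip
\emph{Step 1: $w$ is constant.} If $X$ starts at $x\in\bbH$, then $X_1-e_1\in\bbH$, so
\[
\widetilde W_k(\tau_{e_1}\xi_1)\geq V_k(\tau_{X_1}\xi_1)-K2^{-k/2}(\|x\|+C).
\]
Take $\bbE_\eta$, use \eqref{slow} and optimize over $x$. This gives $P\tau_{e_1}\widetilde W_k\geq\widetilde W_k-C2^{-k/2}$. By Fatou's lemma $P\tau_{e_1}w\geq w$, and equality holds because both sides have the same mean. The Markov operator $P\tau_{e_1}$ preserves $\mu$ and is positivity improving, hence ergodic. So $w$ is constant.

\smallskip
\emph{Step 2: $w\leq0$.} Suppose that $w=3\delta>0$. By Lemma \ref{neveu} there are a set $B_0$ with $\mu(B_0^c)<\delta^2/2$ and an integer $k_0$ such that $2^{-k}\sum_{n<2^k}T^n\one_{B_0}\leq\delta$ for all $k\geq k_0$. For a.e.\ $\eta$, some pair $(k,x)$ with $k\geq k_0$ and $x\in\bbH$ satisfies
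\begin{equation}\label{good}
V_k(\tau_x\eta)-K2^{-k/2}\|x\|>2\delta.
\end{equation}
We can thus fix a finite list of such pairs so that the set $G$ of those $\eta$ for which a listed pair satisfies \eqref{good} has $\mu(G^c)<\delta^2/2$. Let $L$ be the largest value of $2^k$ in the list, and let $B:=B_0\cap G$.

We build a steered walk in consecutive stages. Suppose that a stage begins at time $n$.
\begin{itemize}
\item If $\zeta_n\notin G$, make one step with $b_n=1$. Since $\zeta_n\notin B$, the gain is $1\geq\delta$.
\item If $\zeta_n\in G$, take the first listed pair $(k,x)$ satisfying \eqref{good} at $\zeta_n$. Run the steered walk of Lemma \ref{pursuit} from the current position for $2^k$ steps. Since $B\subset B_0$, the conditional expectation of the total gain of this stage is at least $\delta2^k$.
\end{itemize}
Sum over the stages that begin before time $N$. The last of them overshoots $N$ by at most $L$ steps, and $\Gamma^B_n\leq1$. Hence $\sum_{n<N}(\bbE_\mu[\Gamma_n^B]-\delta)\geq-L$ for all $N$. Summation by parts and Lemma \ref{key} yield
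\[
\delta-(1-\beta)L\leq(1-\beta)\sum_n\beta^n\bbE_\mu[\Gamma^B_n]\leq\mu(B^c)^{1/2}.
\]
As $\mu(B^c)<\delta^2$, this is false for $\beta$ close to $1$.

\smallskip
\emph{Step 3: conclusion.} Fix $\delta\in(0,1)$ and let $B_n:=\{\sup_{k\geq n}\widetilde W_k>\delta\}$. By Step 2, $\mu(B_n)\to0$. Suppose that $W_k(\eta)>2\delta$ for some $k\geq n$. Then $V_k(\tau_x\eta)>2\delta$ for some $x$ with $\|x\|\leq2^{k/2}$. Consequently $\tau_{x-z}\eta\in B_n$ for every $z\in\bbH$ with $\|z\|\leq\delta2^{k/2}/K$. By \eqref{vol}, these points $x-z$ fill a fraction at least $c_\delta>0$ of the ball $U_k:=\{y:\|y\|\leq2^{1+k/2}\}$. Again by \eqref{vol}, Lemma \ref{maximal} applies to these balls, and gives
\[
\mu\Big(\sup_{k\geq n}W_k>2\delta\Big)\leq C_\delta\,\mu(B_n)\longrightarrow0.\qedhere
\]
\end{proof}

By Lemma \ref{limsup}, the functions $Z_k:=\sup_{j\geq k}W_j^+$ decrease to $0$. We have no rate for this convergence. However, reversibility gives a summable bound on their space-time oscillations.

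\begin{Lemma}\label{summable}
There is a summable sequence $(q_k)$ such that, for all $\delta\in(0,1)$, $k\leq n$ and $0\leq t\leq2^n$,
\[
\bbP_\mu\big(Z_k(\xi_0)\leq\delta,\ V_k(\eta_t)>3\delta\big)\leq C_\delta\,2^{(d+2)(n-k)/2}q_k.
\]
\end{Lemma}

\begin{proof}
We first check that
\begin{equation}\label{reg}
|\tau_xZ_k-Z_k|\leq2^{-k/2}\|x\|,\qquad P^tZ_k\geq Z_k-C2^{-k/2}\sqrt t.
\end{equation}
It suffices to prove this for each $W_j$ with $j\geq k$, because both properties pass to suprema and hold for the zero function. The first is the triangle inequality. For the second, start $X$ at $x$ and write
\[
W_j(\xi_t)\geq V_j(\tau_{X_t}\xi_t)-2^{-j/2}\big(\|x\|+\|X_t-x\|\big).
\]
Then take $\bbE_\eta$, use \eqref{tail} and \eqref{slow}, and optimize over $x$.

Now fix $x$ and $t$. The operator $Q:=\frac12(\tau_x+\tau_{-x})P^t$ is self-adjoint, and $(1-Q)Z_j\leq C2^{-j/2}(\|x\|+\sqrt t)$ by \eqref{reg}. Since $Z_j\geq Z_{j+1}$ and $Z_j\to0$ in $L^2(\mu)$, telescoping gives
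\begin{align}
\bbE_\mu\big[(Z_k(\tau_x\xi_t)-Z_k(\xi_0))^2\big]&=2\langle Z_k,(1-Q)Z_k\rangle\notag\\
&=2\sum_{j\geq k}\big\langle Z_j-Z_{j+1},(1-Q)(Z_j+Z_{j+1})\big\rangle\notag\\
&\leq C2^{-k/2}(\|x\|+\sqrt t)\,q_k,\label{osc}
\end{align}
where $q_k:=\sum_{j\geq k}2^{(k-j)/2}\mu(Z_j-Z_{j+1})$. We have $\sum_kq_k\leq C\mu(Z_0)<\infty$.

Let $\cN\subset\bbZ^d$ be a maximal set of points at mutual distance larger than $\delta2^{k/2}$. For $i\geq1$, let $\cN_i:=\{z\in\cN:\|z\|\leq(i+1)2^{n/2}\}$. By \eqref{vol}, $\#\cN_i\leq C_\delta(i2^{(n-k)/2})^{d+1}$.

Suppose that the event in the statement occurs, and let $i$ be such that $i-1\leq2^{-n/2}\|X_t\|<i$. Some $z\in\cN_i$ lies within distance $\delta2^{k/2}$ of $X_t$. By \eqref{reg} and $Z_k\geq V_k$, it satisfies $Z_k(\tau_z\xi_t)-Z_k(\xi_0)>\delta$. The existence of $z\in\cN_i$ with this last property depends on the environment only. We condition on the environment and apply \eqref{tail}, then use a union bound and \eqref{osc}. The probability in the statement is therefore at most
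\[
\sum_{i\geq1}Ce^{-c(i-1)^2}\cdot C_\delta\big(i2^{(n-k)/2}\big)^{d+1}\cdot C\delta^{-2}\,i2^{(n-k)/2}q_k.\qedhere
\]
\end{proof}

\subsubsection{Almost sure bound}
We can now prove Proposition \ref{null}. Fix $\delta\in(0,1)$ and set $\Sigma_t:=\sum_{i<t}(g(\eta_i)-3\delta)$. Choose $m$ with $3\sum_{j\geq m}2^{-j/4}\leq\delta$. For large $n$ let
\[
k_0:=\lceil n/2\rceil,\qquad k_1:=n-m,\qquad E_n:=\{Z_{k_0}(\xi_0)\leq\delta\}.
\]
By Lemma \ref{limsup}, a.s.\ $E_n$ occurs for all large $n$.

For $k_0\leq k\leq k_1$, let $\theta_k$ be the first multiple $t$ of $2^k$ in $[0,2^n)$ with $V_k(\eta_t)>3\delta$, and let $\theta_k:=2^n$ if there is none. Put $\theta_{k_0-1}:=0$. These are stopping times for the natural filtration $(\cF_t)$ of $(\eta_t)$. Since $Z_k\leq Z_{k_0}$, Lemma \ref{summable} and a union bound over $t$ give
\begin{equation}\label{pi}
\bbP_\mu(E_n,\ \theta_k<2^n)\leq\pi_{n,k}:=C_\delta2^{(d+4)(n-k)/2}q_k.
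\end{equation}
Let $\Delta_k$ be the maximum of $\Sigma_t-\Sigma_{\theta_{k-1}}$ over $\theta_{k-1}\leq t\leq\theta_k$, with $\Delta_k:=0$ if $\theta_k\leq\theta_{k-1}$. By induction on $k$,
\begin{equation}\label{chain}
\max_{t\leq\theta_k}\Sigma_t\leq\Delta_{k_0}+\dots+\Delta_k.
\end{equation}

To bound $\Delta_k$, take $t\leq\theta_k$ and cut $[\theta_{k-1},t)$ at the multiples of $2^k$. There are at most two incomplete blocks, which together contribute at most $2^{k+1}$. A complete block $[s,s+2^k)$ has $s<\theta_k$, so $V_k(\eta_s)\leq3\delta$. Its contribution is thus at most
\[
\sum_{s\leq i<s+2^k}g(\eta_i)-2^kV_k(\eta_s).
\]
These variables are martingale differences bounded by $2^{k+1}$, and there are at most $2^{n-k}$ of them. The maximal form of Azuma's inequality, at level $2^{n-(n-k)/4}$, gives
\begin{equation}\label{azuma}
\bbP_\mu\big(\Delta_k>3\cdot2^{n-(n-k)/4}\ \big|\ \cF_{\theta_{k-1}}\big)\leq\lambda_{n-k},\qquad\lambda_j:=\exp(-2^{j/2}/8).
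\end{equation}

Note that $\Delta_k=0$ unless $\theta_{k-1}<2^n$, and that $E_n\cap\{\theta_{k-1}<2^n\}\in\cF_{\theta_{k-1}}$. Combining \eqref{pi}, \eqref{chain} and \eqref{azuma} with the choice of $m$, we get
\[
\bbP_\mu\Big(E_n,\ \max_{t\leq2^n}\Sigma_t>\delta2^n\Big)\leq\pi_{n,n-m}+\lambda_{\lfloor n/2\rfloor}+\sum_{k=k_0+1}^{k_1}\pi_{n,k-1}\lambda_{n-k}.
\]
The right-hand side is summable in $n$, because $\sum_kq_k<\infty$ and $\sum_j2^{(d+4)j/2}\lambda_j<\infty$. By the Borel--Cantelli lemma, a.s.\ $\max_{t\leq2^n}\Sigma_t\leq\delta2^n$ for all large $n$. Hence $\limsup_t\frac1t\sum_{i<t}g(\eta_i)\leq5\delta$. As $\delta$ is arbitrary, Proposition \ref{null} is proved, and so is Theorem \ref{main}. \qed

\subsection{Proof of Proposition \ref{gap}}
We derive an inequality of Lasota--Yorke type, and combine it with a minorization through a weighted norm, as in the proof of Harris' theorem in \cite{HM}.

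Let $R$ bound the range of the jumps. Construct the walk by thinning a Poisson process $(N_t)$ of rate $\Lambda>0$, independent of the environment. Given the environment, $X_t=x$ has probability at most $m_t(x):=\bbP(RN_t\geq|x|_\infty)$, and $X_t=0$ has probability at least $e^{-\Lambda t}$. So, for $f\geq0$,
\begin{equation}\label{sandwich}
e^{-\Lambda t}P_tf\leq\Pi_tf\leq\sum_xm_t(x)\tau_xP_tf.
\end{equation}
In particular $\Pi_t$ is bounded on $L^2(\mu)$, with norm at most $M_t:=\sum_xm_t(x)\leq C(1+t)^d$.

Fix $t>0$ with $M_te^{-\gamma t}\leq1/6$. Write $U:=\Pi_t^*$, $M:=M_t$ and $\beta:=e^{-\Lambda t}$. The operator $U$ preserves the mean. By \eqref{sandwich}, $U-\beta P_t$ preserves positivity, so its norm on $L^1(\mu)$ is $1-\beta$. If $\mu(f)=0$, the spectral gap and \eqref{sandwich} yield
\begin{align*}
\|Uf\|_1&\leq(1-\beta)\|f\|_1+\beta e^{-\gamma t}\|f\|_2,\\
\|Uf\|_2&\leq M\big\|P_t|f|\big\|_2\leq M\|f\|_1+Me^{-\gamma t}\|f\|_2.
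\end{align*}
The norm $\|f\|_*:=\|f\|_1+\frac\beta{2M}\|f\|_2$ is equivalent to $\|f\|_2$, and for $\mu(f)=0$ we get
\begin{equation}\label{contr}
\|Uf\|_*\leq\Big(1-\frac\beta2\Big)\|f\|_1+\frac32\beta e^{-\gamma t}\|f\|_2\leq\Big(1-\frac\beta2\Big)\|f\|_*.
\end{equation}
Thus $U$ has a unique fixed point $h\in L^2(\mu)$ of mean $1$, namely $h=\lim_nU^n1\geq0$. By uniqueness, $\Pi_s^*h=h$ for all $s$. Moreover $h\geq\beta P_th>0$ by Lemma \ref{improving}. Estimate \eqref{expo} follows from \eqref{contr} by duality and the semigroup property. In particular $h\mu$ is ergodic. The law of large numbers then follows from Birkhoff's theorem, since the martingale $X_t-\int_0^t\sum_yy\,c(y,\eta_s)\,ds$ is $o(t)$ a.s.

Finally, let the rates be affine in $\e$ on a compact interval. The same $R$, $\Lambda$ and $t$ serve for all $\e$. The generator of $(\eta_t)$ is $\cL_{\rm env}$ plus a bounded operator affine in $\e$, so $U=U_\e$ is an entire function of $\e$ by the Dyson--Phillips expansion. By \eqref{contr}, $1-U_\e$ is invertible on the functions of mean zero for $\e$ in the interval, hence also in a complex neighbourhood of it. So $h_\e=1+(1-U_\e)^{-1}(U_\e1-1)$ is analytic there, and so is the velocity. \qed

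\subsection{Proof of Proposition \ref{counter}}
Let $\omega:=\one_{3\bbZ}$ and let $\mu$ be uniform on $\{\omega,\tau_1\omega,\tau_2\omega\}$. Take $\cL_{\rm env}f:=3(\mu(f)-f)$. This Feller process satisfies Assumption \ref{A1} and has gap $3$. The only nonzero unperturbed rates are
\begin{align*}
r(1,\eta)&:=5-2\eta(1)-2\eta(2),& r(2,\eta)&:=\eta(2),\\
r(-1,\eta)&:=5-2\eta(0)-2\eta(1),& r(-2,\eta)&:=\eta(0).
\end{align*}
They satisfy \eqref{abfcond}. Label $\tau_i\omega$ by $i\in\{0,1,2\}$. The environment seen by the perturbed walker is then the three-state chain with rates
\[
q_{01}=7+\e,\qquad q_{02}=4-\e,\qquad q_{10}=7,\qquad q_{12}=q_{20}=q_{21}=4.
\]
Its invariant law is proportional to $(72,\,72+4\e,\,72-7\e)$. The local drift equals $2\e$ in state $0$ and vanishes in the other two states. Hence $v(\e)=144\e/(216-3\e)=48\e/(72-\e)$. \qed

\subsection{Proof of Proposition \ref{griff}}
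Let $\mathcal G_x$ be generated by the trajectories at the sites to the right of $x$. These trajectories do not depend on the initial value, the clock or the coins at $x$. Given $\mathcal G_x$, the spin at $x$ therefore starts from a fair sign and flips at rate $\frac12(1-\xi_u(x+1))$ at time $u$.

Take $u_1\leq\dots\leq u_p$. If $p$ is odd, then $\bbE_\mu[\prod_i\sigma_{u_i}(x)\,|\,\mathcal G_x]=0$ by symmetry. If $p$ is even, the product equals $(-1)^N$, where $N$ is the number of flips in $I:=[u_1,u_2]\cup\dots\cup[u_{p-1},u_p]$. Hence
\begin{align}
\bbE_\mu\Big[\prod_{i=1}^p\sigma_{u_i}(x)\,\Big|\,\mathcal G_x\Big]&=\exp\Big(-\int_I\frac{1-\sigma_u(x+1)}2\,du\Big)\notag\\
&=e^{-|I|/2}\sum_{j\geq0}\frac1{2^jj!}\int_{I^j}\prod_{i=1}^j\sigma_{w_i}(x+1)\,dw.\label{expand}
\end{align}
By the first line, a product of spins at a single site has nonnegative mean, and positive mean if $p$ is even. For a product involving several sites, let $x$ be the leftmost one and condition on $\mathcal G_x$. The mean is then either zero or, by \eqref{expand}, a combination with nonnegative weights of means of products that span a shorter interval of sites. The first claim follows by induction on the length of that interval.

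Next, fix $t$ and let $C_y(u,u'):=\bbE_\mu[\sigma_u(0)\sigma_{u'}(0)\sigma_t(y)]$ for $y\geq1$ and $u\neq u'$. Apply \eqref{expand} with $x=0$. Every term contributes a nonnegative amount. If $y=1$, the term $j=1$ is positive, because $\bbE_\mu[\sigma_w(1)\sigma_t(1)]>0$. If $y\geq2$, the term $j=2$ is a positive multiple of $\int_{I^2}C_{y-1}$, by translation invariance. By induction, $C_y>0$ for all $y\geq1$.

Finally, substitute $\xi=(1+\sigma)/2$ in \eqref{crit}. The three terms with a single spin at their leftmost site have mean zero. The remaining term equals $C_y(0,t+s)/4>0$. \qed

\appendix

\section{Useful facts from ergodic theory}\label{app}

An operator is \emph{positivity improving} if it maps every nonzero $f\geq0$ to a function which is positive a.e. The first fact is a case of \cite[Theorem XIII.44]{RS}.

\begin{Lemma}\label{improving}
Under Assumption \ref{A1}, the operators $P_t$, $t>0$, and $\int_0^\infty e^{-t}P_t\,dt$ are positivity improving.
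\end{Lemma}

\begin{Lemma}\label{neveu}
Let $T$ be a Markov kernel with $\mu T\ll\mu$ and with no invariant probability $\nu\ll\mu$. Then there are sets $B$, with $\mu(B)$ arbitrarily close to $1$, such that $\|\frac1n\sum_{i<n}T^i\one_B\|_\infty\to0$.
\end{Lemma}

\begin{proof}
By Neveu's theorem \cite[Section 3.4]{K}, there are a bounded function $h$, positive a.e., and integers $n_1<n_2<\cdots$ such that $\|\sum_jT^{n_j}h\|_\infty=:C<\infty$. Let $A_n:=\frac1n\sum_{i<n}T^i$. For each $j$ we have $\|A_nh-A_nT^{n_j}h\|_\infty\to0$. Averaging over $j\leq m$ gives $\limsup_n\|A_nh\|_\infty\leq C/m$, for every $m$. Now take $B=\{h>c\}$ with $c>0$ small.
\end{proof}

The last fact is Tempelman's maximal inequality, see \cite[Section 6.4]{K}.

\begin{Lemma}\label{maximal}
Let $\tau$ be an action of $\bbZ^d$ preserving $\mu$. Let $U_1\subset U_2\subset\cdots$ be finite sets containing $0$, with $\#(U_k-U_k)\leq M\,\#U_k$. Then, for every measurable $B$ and every $c>0$,
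\[
\mu\Big(\sup_k\frac1{\#U_k}\sum_{x\in U_k}\tau_x\one_B>c\Big)\leq\frac Mc\,\mu(B).
\]
\end{Lemma}

\end{document}
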